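\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\renewcommand{\thesubsection}{\thesection.\Alph{subsection}}
\numberwithin{equation}{subsection}
\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\FV}{\mathrm{FV}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Dehn functions of linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no computable function bounds the Dehn functions of finitely presented linear groups. This holds already for solvable subgroups of $\GL_N(\Z[x])$, with $N$ fixed, and it holds for subgroups of the groups $\SL_N(\Z)$. In contrast, we prove that every finitely presented metabelian group has an at most exponential Dehn function.
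\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Dehn function of matrix groups}

Given a finite presentation of a group $G$, the area of a relation is the least number of conjugates of relators, or of their inverses, of which it is a product. The Dehn function $\delta_G(n)$ is the largest area of a relation of length at most $n$. Up to the usual equivalence, it depends only on $G$. This paper is about how large $\delta_G$ can be when $G$ is a group of matrices.

The familiar examples are small. Nilpotent groups have a polynomially bounded Dehn function, while the Baumslag--Solitar group $\Z[1/2]\rtimes\Z$ and the lattices in SOL have an exponential one. Cornulier and Tessera \cite{CT} proved that nothing else occurs among connected Lie groups and polycyclic groups. They also decided between the two cases, in terms of the weights and the second homology of a nilpotent Lie algebra. Since solvable subgroups of $\GL_N(\Z)$ are polycyclic, this settles the matter for such groups. One would like to know how much of this survives for other matrix groups.

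One restriction is classical. Finitely generated linear groups have a solvable word problem, which in characteristic zero is even solvable in logarithmic space \cite{LZ}. So a finitely presented linear group has a computable Dehn function. A question going back to Gersten (see the introduction of \cite{KMS}) asks whether these functions admit a uniform upper bound, and we know of no earlier example growing faster than exponentially. We show that computability is the only restriction on their size.

\begin{ithm}\label{tA}
For every computable function $f$, there is a finitely presented linear group $G$ with $\delta_G\succcurlyeq f$.
\end{ithm}

\subsection{Main results}

The theorem on solvable subgroups of $\GL_N(\Z)$ can be extended in two directions: by enlarging the ring, or by dropping solvability. Theorem \ref{tA} holds in each of them separately.

\begin{ithm}\label{tB}
Let $\kk$ be $\Z$ or a prime finite field. There is an integer $N$ such that, for every computable function $f$, the group $\GL_N(\kk[x])$ has a finitely presented subgroup $G$, solvable of derived length at most $3$, with $\delta_G\succcurlyeq f$.
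\end{ithm}

The same construction shows that, over these rings, there is no effective analogue of the criteria for finite presentability due to Bieri--Strebel and to Abels.

\begin{ithm}\label{tC}
For $\kk$ and $N$ as in Theorem \ref{tB}, no algorithm decides, given a finite subset of $\GL_N(\kk[x])$ generating a solvable group, whether this group is finitely presented.
\end{ithm}

\begin{ithm}\label{tD}
For every computable function $f$, some right-angled Artin group has a finitely presented subgroup $G$ with $\delta_G\succcurlyeq f$.
\end{ithm}

Every right-angled Artin group embeds in some $\SL_N(\Z)$ \cite{HsW} and in some mapping class group \cite{Ko}, so the same holds for subgroups of these groups.

The derived length in Theorem \ref{tB} cannot be lowered. In fact the exponential upper bound of \cite{CT} does extend to metabelian groups, of any rank.

\begin{ithm}\label{tE}
Every finitely presented metabelian group has an at most exponential Dehn function.
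\end{ithm}

This is sharp, and improves the bound $2^{n^{2k}}$ of Wang \cite{Wa}, where $k$ is the rank of the abelian quotient.

Three points are left open. We do not compute the Dehn functions of our examples up to equivalence. In Theorem \ref{tD} the ambient group depends on $f$. We do not decide whether the polynomial--exponential alternative holds for metabelian groups.

\subsection{Earlier work and description of the strategy}

The closest earlier result is due to Kharlampovich, Myasnikov and Sapir \cite{KMS}. Building on \cite{Kh}, they constructed finitely presented, residually finite, $3$-step solvable groups with arbitrarily hard word problem, hence with arbitrarily large Dehn function. A linear group cannot have a hard word problem, so the size of the Dehn function must have another source. We use a machine that \emph{always} halts, but slowly. The relations expressing that it halts are then easy to recognize and expensive to prove.

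\smallskip\noindent{\bf Solvable groups.}
We start from a finitely presented linear group $\tilde G$ whose centre is infinitely generated, like that of Abels' group \cite{Ab}. It is a streamlined form of the construction in \cite{Kh,KMS}, from which we borrow the marker generators, the auxiliary torus, and the idea of viewing Baumslag's ring \cite{Ba} as a module of rank $3$ over a polynomial ring. A central subgroup of $\tilde G$ has a basis indexed by the configurations of a machine, and finitely many extra relators identify each configuration with its successor.

The new step is to kill this central subgroup entirely. We arrange that the quotient is linear, whatever the machine. It is finitely presented when the machine always halts, and a filling of a short central word must then retrace a long computation. As in \cite[\S 11]{CT}, the lower bound comes from controlling the conjugating elements in a filling.

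\smallskip\noindent{\bf Integral matrices.}
Fibre products over Rips' construction are a standard source of subgroups of right-angled Artin groups. Bridson \cite{Br} used them for decision problems, and in the same paper gave subgroups with exponential Dehn function. Superexponential examples inside CAT(0) groups are due to Brady and Tran \cite{BT}. We observe that the Dehn function of a fibre product over $Q$ dominates the filling volume of $2$-spheres in $Q$. Groups in which this volume is a tower of exponentials were built in \cite{BBD}. We make it arbitrarily large, using an encoding of machines in the style of Aanderaa and Cohen \cite{AC}.

\smallskip\noindent{\bf Metabelian groups.}
We follow the Bieri--Strebel proof \cite{BS} that commutation relations propagate, but we advance by steps proportional to the distance rather than by bounded steps.

\subsection{Guidelines}

Section \ref{s:pre} is used throughout. Theorems \ref{tB} and \ref{tC} are proved in Sections \ref{s:cover} and \ref{s:solv}. Theorem \ref{tD} is proved in Section \ref{s:int} and Theorem \ref{tE} in Section \ref{s:meta}; each of these two sections depends only on Section \ref{s:pre}.

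\section{Preliminaries on presentations and machines}\label{s:pre}

\subsection{Dehn function and finite presentability}

We write $f\preccurlyeq g$, or $g\succcurlyeq f$, if $f(n)\le Cg(Cn)+Cn+C$ for some constant $C$ and all $n$. Up to the resulting equivalence, the Dehn function is unchanged by a change of finite presentation or by passing to a subgroup of finite index. The letter $C$ denotes constants that depend on the groups and presentations at hand, and may change from line to line.

\begin{lem}[{\cite[\S 2.D]{CT}}]\label{conj}
In a finite presentation, a relation of length $n$ and area $\alpha$ is freely equal to a product of $\alpha$ conjugates of relators or their inverses, with conjugating words of length at most $n+C\alpha$.
\end{lem}

Let $Q$ be a finitely generated abelian group and $A$ a finitely generated $\Z Q$-module. For a nonzero homomorphism $\chi:Q\to\R$, put $Q_\chi=\{\chi\ge0\}$. The module $A$ is {\bf tame} if, for every such $\chi$, it is finitely generated over $\Z Q_\chi$ or over $\Z Q_{-\chi}$.

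\begin{thm}[Bieri--Strebel \cite{BS}]\label{bs}
The module $A$ is finitely generated over $\Z Q_\chi$ if and only if some $\lambda\in\Z Q$ with support in $\{\chi>0\}$ acts on $A$ as the identity. An extension of $A$ by $Q$ is finitely presented if and only if $A$ is tame.
\end{thm}

\begin{lem}\label{baum}
Let $T$ be free abelian with basis $\mathsf t_1,\mathsf s_1,\dots,\mathsf t_d,\mathsf s_d$. Let $A$ be a finitely generated $\Z T$-module which is a direct sum of submodules on each of which, for each $i$, either $\mathsf s_i=1+\mathsf t_i$ or $\mathsf s_i=\mathsf t_i=1$. Then $A\rtimes T$ is finitely presented.
\end{lem}

\begin{proof}
Given $\chi\ne0$, choose $i$ such that the three numbers $0,\chi(\mathsf t_i),\chi(\mathsf s_i)$ are not all equal. After replacing $\chi$ by $-\chi$ if necessary, their minimum is attained only once. Dividing $1+\mathsf t_i-\mathsf s_i$ by the corresponding term gives an element $\lambda$ as in Theorem \ref{bs} for the summands of the first kind. For those of the second kind, one of $\mathsf t_i^{\pm1},\mathsf s_i^{\pm1}$ serves as $\lambda$. So $A$ is tame.
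\end{proof}

\subsection{Piecewise affine systems}

The following machines are the generalized Collatz maps of Conway \cite{Co}, with states.

\begin{defn}
A {\bf system} consists of a finite set $\Sigma$ of states, a modulus $m\ge1$, and a self-map $\Phi$ of $\Sigma\times\Z$ of the following form. For each $q\in\Sigma$ and $0\le i<m$, there are a state $q'$, a {\bf slope} $a=a_{q,i}\ge1$ and an integer $b\ge0$ such that
\[\Phi(q,mj+i)=(q',aj+b)\qquad\text{for all }j\in\Z.\]
The {\bf shape} of the system is the datum of $\Sigma$, $m$ and the slopes. The system is {\bf mortal} if some finite set $\Omega$ with $\Phi(\Omega)\subset\Omega$ meets every forward orbit. We then fix such an $\Omega$, and let $\tau(c)$ be the least $l\ge0$ with $\Phi^l(c)\in\Omega$.
\end{defn}

We call $c=(q,n)$ a configuration and $n$ its value. Note that $\Phi$ preserves $\Sigma\times\N$. Fix a standard enumeration $(f_e)$ of the partial computable functions $\N\to\N$.

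\begin{prop}\label{univ}
There is a computable sequence of systems $\Phi_e$, all of the same shape, and a state $q_0$, with the following properties.
\begin{enumerate}
\item If $f_e$ is total, then $\Phi_e$ is mortal and $\tau(q_0,2^j)\ge f_e(j)-|\Omega|$ for all $j>e$.
\item If $f_e$ is nowhere defined, then $\Sigma\times\N$ contains infinitely many pairwise disjoint forward orbits.
\end{enumerate}
\end{prop}

\begin{proof}
A counter machine has finitely many states and finitely many counters with values in $\N$. An instruction either increments a counter, or branches according to whether a counter is zero and decrements it if it is not. Such machines compute all partial computable functions \cite{Mi}. So there is a counter machine $\mathcal U$ with the following behaviour. Started with $j$ and $2(j-e)$ in its two input counters, where $j>e$, and with its other counters empty, it halts if and only if $f_e(j)$ is defined, and then after at least $f_e(j)$ steps.

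Add four counters: an input $I$, a bound $B$, a clock, and an auxiliary counter for copying. Attach a different prime to each counter, with $2$ attached to $I$ and $3$ to the second input counter of $\mathcal U$. We read the counters as the valuations of a nonzero integer $n$ at these primes. An instruction then multiplies or divides $n$ by a prime, or leaves it unchanged, according to its residue modulo $m$, where $m$ is three times the product of the primes. Starting from $q_0$, the system $\Phi_e$ runs the following cycle. (Clocks are used for the same purpose in \cite{KMS}.)
\begin{enumerate}
\item[(a)] Empty all counters except $I$ and $B$, and increment $B$.
\item[(b)] Copy $I$ and $2I$ to the input counters of $\mathcal U$, and copy $B$ to the clock, restoring $I$ and $B$.
\item[(c)] Add $3\cdot 9^e$ to $n$, then divide $n$ by $9$ as long as possible. If now $n\equiv3\pmod 9$, subtract $3$ and continue. Otherwise go to a final state $h$.
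\item[(d)] Run $\mathcal U$, decrementing the clock before each instruction. If the clock is empty, return to $q_0$. If $\mathcal U$ halts, go to $h$.
\end{enumerate}
In state $h$, put $\Phi_e(h,n)=(h,\lfloor n/2\rfloor)$. All these rules have the required form, and $e$ enters only through one additive constant. So the shape is independent of $e$.

When (c) is reached from $q_0$, we have $n=9^Iu$ with $u$ prime to $3$. If $I\le e$, then $n+3\cdot9^e=9^I(u+3\cdot 9^{e-I})$, and we go to $h$. If $I>e$, then $n+3\cdot9^e=9^e(9^{I-e}u+3)$, and (c) replaces $n$ by $9^{I-e}u$. So in this case (d) runs $\mathcal U$ on the input $(I,2(I-e))$, for at most $B$ steps.

Suppose that $f_e$ is total, and consider an orbit along which the value is never $0$. Every loop in (a)--(c) decreases a valuation, and (d) is limited by the clock. So the orbit reaches $h$ or $q_0$. From $q_0$ on, each cycle preserves $I$ and increases $B$, so the orbit reaches $h$ in any case. It then reaches $(h,-1)$. Thus every orbit meets the finite set $\Omega_0=(\Sigma\times\{0\})\cup\{(h,-1)\}$. Applying this to the points of $\Phi_e(\Omega_0)$ shows that the union $\Omega$ of the forward orbits of the points of $\Omega_0$ is finite. So $\Phi_e$ is mortal. For $j>e$, the orbit of $(q_0,2^j)$ contains at least $f_e(j)$ distinct points before reaching $h$. This proves (1).

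Suppose that $f_e$ is nowhere defined, and let $u>0$ be prime to $m$. The orbit of $(q_0,2^{e+1}u)$ visits $q_0$ infinitely often, and at each visit the part of the value prime to $m$ is $u$. Different $u$ therefore give disjoint orbits.
\end{proof}

Both of our constructions produce an inequality of the same form, which we exploit once and for all.

\begin{lem}\label{growth}
For every computable $f$ there is an index $e$, with $f_e$ total, such that the following holds. If $\delta$ is a nondecreasing function and $\Phi_e$ satisfies
\begin{equation}\label{record}
\tau(q_0,n)\le C\bigl(2^n+\delta(C2^n)\bigr)\qquad\text{for all }n\in\N,
\end{equation}
then $\delta(n)\ge f(n)$ for all large $n$.
\end{lem}

\begin{proof}
We may assume that $f$ is nondecreasing. Put $\ell_j=2^{2^{j+1}}$ and choose $e$ with $f_e(j)=j(f(\ell_{j+1})+\ell_j)$. Taking $n=2^j$ in \eqref{record} gives $f_e(j)-|\Omega|\le C(\ell_j+\delta(\ell_j))$ for large $j$. Hence $\delta(\ell_j)\ge f(\ell_{j+1})$ for large $j$, and the claim follows by monotonicity.
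\end{proof}

\section{A finitely presented group of Abels type}\label{s:cover}

\subsection{The ring}

Let $\kk$ be $\Z$ or a prime finite field, and put
\[O=\kk[t,t^{-1},(1+t)^{-1}],\qquad \theta=t+t^{-1}(1+t)^{-1}.\]

\begin{lem}\label{ring}
The ring $O$ is free over the polynomial ring $\kk[\theta]$, with basis $1,t,t^2$.
\end{lem}

\begin{proof}
We have $t(1+t)(\theta-t)=1$. So $t$ and $1+t$ are units of $\kk[\theta][t]$, and $t$ is a root of a monic cubic over $\kk[\theta]$. Thus $1,t,t^2$ span $O$. They are independent because $\theta$ is a rational function of degree $3$.
\end{proof}

Let $O_1,O_2$ be two copies of $O$, with elements $t_i,\theta_i\in O_i$, and put $R=O_1\otimes_\kk O_2$. Then $R$ is free over $\kk[\theta_1,\theta_2]$, with basis
\[\mathcal B=\{t_1^it_2^j:\ 0\le i,j\le2\}.\]
For $i=1,2$, let $T_i$ be free abelian with basis $\mathsf t_i,\mathsf s_i$. It maps to $O_i^\times$ by $\mathsf t_i\mapsto t_i$ and $\mathsf s_i\mapsto1+t_i$. Let $T_0$ be a separate copy of $T_1\times T_2$, mapping to $R^\times$ in the same way, and put $O_0=R$. For $j=0,1,2$, the image of $T_j$ spans $O_j$ additively.

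\subsection{The group}

Let $M$ be a finitely generated $R$-module, and let $W$ be the direct sum of eight copies of $M$:
\[W=\bigoplus_{S\subset\{0,1,2\}}M\eps_S .\]
We call these summands {\bf layers}, and abbreviate $\eps_{\{0,1\}}$ to $\eps_{01}$, and so on.

Let $A_j$ be the image of $O_j$ in $\operatorname{End}(M)$. Let $L_j=A_j\rtimes T_j$, where $T_j$ acts on $A_j$ by multiplication by inverses. We make $L_j$ act on $W$ as follows. It fixes pointwise the layers with $j\in S$. If $j\notin S$, then $T_j$ acts on $M\eps_S$ by multiplication, and $r\in A_j$ acts by
\[v\eps_S\longmapsto v\eps_S+rv\,\eps_{S\cup\{j\}}.\]
The three actions are $R$-linear and commute with each other. We put
\[\Gamma=L_0\times L_1\times L_2,\qquad \tilde G=W\rtimes\Gamma .\]
The group $L_j$ is generated by $T_j$ and the element $y_j\in A_j$ corresponding to $1$. The group $\tilde G$ is solvable of derived length at most $3$, and the top layer $M\eps_{012}$ is central in it.

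\subsection{Finite presentation}

\begin{prop}\label{fp}
The group $\tilde G$ is finitely presented.
\end{prop}

\begin{proof}
Put $\Lambda=L_1\times L_2$ and $T=T_1\times T_2$. Let $\mu_1,\dots,\mu_d$ generate $M$ over $R$. Consider the subgroups
\[X=\bigoplus_{0\notin S}M\eps_S,\qquad V=M\eps_\emptyset\oplus M\eps_0\]
of $W$. Let $D$ be the $T$-submodule of $W$ generated by the elements $\mu_i\eps_S$ with $S\subset\{1,2\}$ or $S=\{0\}$. It contains $V$. By Lemma \ref{baum}, the three groups $\Gamma$, $X\rtimes T_0$ and $D\rtimes T$ are finitely presented.

Let $\hat G$ be the quotient of their free product by the following finite set of relations.
\begin{enumerate}
\item[(i)] The two copies of each generator of $T_0$ and of $T$ are identified, and so are the two copies of each $\mu_i\eps_S$ with $S\subset\{1,2\}$.
\item[(ii)] For each generator $g$ of $\Lambda$ and each $w=\mu_i\eps_S$ with $S\subset\{1,2\}$, the conjugate $gwg^{-1}$ equals the element $g\cdot w$ of $X$.
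\item[(iii)] For each generator $g$ of $L_0$ and each $w=\mu_i\eps_\emptyset$ or $w=\mu_i\eps_0$, the conjugate $gwg^{-1}$ equals the element $g\cdot w$ of $V\subset D$.
\end{enumerate}
There is a surjection $\pi:\hat G\to\tilde G$, injective on each of the three factors. We view these as subgroups of $\hat G$, and prove that $\pi$ is injective.

The group $\Lambda$ commutes with $T_0$, and $X$ is generated by the $T_0$-conjugates of the elements $w$ in (ii). So (ii) holds for all $g\in\Lambda$ and $w\in X$. Likewise, using $T$ in place of $T_0$, (iii) holds for all $g\in L_0$ and $w\in V$. In particular, $L_0$ centralizes $M\eps_0$. Also the two copies of $M\eps_\emptyset$ coincide, since both are generated by the $T$-conjugates of the $\mu_i\eps_\emptyset$.

Since $D$ is abelian, $M\eps_0$ commutes with all $\mu_i\eps_S$ for $S\subset\{1,2\}$. It is centralized by $T_0$, so it commutes with the $T_0$-conjugates of these elements, hence with $X$.

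Let $Y$ be the subgroup generated by the $\Lambda$-conjugates of $M\eps_0$. It is centralized by $L_0$. It commutes with $X$, because $\Lambda$ normalizes $X$. It therefore also commutes with $y_0Xy_0^{-1}$. Now $X$ and $y_0Xy_0^{-1}$ generate a $\Lambda$-invariant subgroup containing $M\eps_0$, hence containing $Y$. So $Y$ is abelian, and so is $XY$.

The group $X$ is generated by the $\Lambda$-conjugates of $M\eps_\emptyset$. Since $L_0$ commutes with $\Lambda$ and normalizes $V$, it normalizes $XY$. Thus $XY$ is normal in $\hat G$ and $\hat G=XY\Gamma$, so that $\ker\pi\subset XY$.

Finally, consider the homomorphism $\nu:X\to XY$ given by $\nu(w)=y_0wy_0^{-1}w^{-1}$. It is $\Lambda$-equivariant and maps $M\eps_\emptyset$ onto $M\eps_0$, so its image is $Y$. The composite $\pi\nu$ sends $v\eps_S$ to $v\eps_{S\cup\{0\}}$. Hence $\pi$ is injective on $Y$, and $\pi(Y)\cap\pi(X)=\{0\}$. So $\pi$ is injective on $XY$.
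\end{proof}

\section{Solvable linear groups and their Dehn function}\label{s:solv}

\subsection{The group associated to a system}

Fix a system $\Phi$, and let $P$ be the product of its slopes. Let $\mathcal C'$ and $\mathcal C''$ be two copies of $\Sigma\times\N$; the copies of a configuration $c$ are written $c'$ and $c''$. Let $\theta_1$ and $\theta_2$ act on these sets by
\begin{align*}
\theta_1(q,n)'&=(q,n+m)', & \theta_2(q,n)'&=(q,n+P)',\\
\theta_1(q,n)''&=(q,n+m)'', & \theta_2(q,n)''&=(q,n+mP/a_{q,i})'',
\end{align*}
where $i$ is the residue of $n$ modulo $m$. On each copy the two maps commute. Two further facts are immediate from the definitions:
\begin{itemize}
\item the map $\varphi_1:c''\mapsto c'$ commutes with $\theta_1$;
\item the map $\varphi_2:c''\mapsto\Phi(c)'$ commutes with $\theta_2$.
\end{itemize}
Define the $R$-modules
\[M'=R\otimes_{\kk[\theta_1,\theta_2]}\kk\mathcal C',\qquad M''=R\otimes_{\kk[\theta_1,\theta_2]}\kk\mathcal C'',\qquad M=M'\oplus M''.\]
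The elements $\xi\otimes c'$ and $\xi\otimes c''$, for $\xi\in\mathcal B$, form a $\kk$-basis of $M$. Extend $\varphi_j$ to a map $M''\to M'$ by $\xi\otimes c''\mapsto\xi\otimes\varphi_j(c'')$.

As an $O_1$-module, $M'$ is the direct sum of three copies of $O_1\otimes_{\kk[\theta_1]}\kk\mathcal C'$, indexed by $1,t_2,t_2^2$. The same holds for $M''$, and with the indices $1$ and $2$ exchanged. Consequently, for $j=1,2$, the modules $M'$ and $M''$ are free of finite rank over $O_j$, with ranks depending only on the shape of $\Phi$, and the map $\varphi_j$ is $O_j$-linear. Hence
\[K_j=\{\varphi_j(v)-v:\ v\in M''\}\]
is a finitely generated $O_j$-submodule of $M$, and $M/K_j\simeq M'$ is free over $O_j$.

Let $W$ and $\tilde G$ be built from $M$ as in Section \ref{s:cover}, and put
\[U=K_2\,\eps_{01}\ \oplus\ K_1\,\eps_{02}\ \oplus\ M\eps_{012}.\]
This is a $\Gamma$-submodule of $W$. Indeed $L_0$ and $L_1$ fix $K_2\eps_{01}$ pointwise, while $L_2$ maps it into $K_2\eps_{01}\oplus K_2\eps_{012}$; the case of $K_1\eps_{02}$ is symmetric. We define
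\[G_\Phi=\tilde G/U=(W/U)\rtimes\Gamma .\]

\subsection{Linearity}

\begin{prop}\label{lin}
The group $G_\Phi$ embeds in $\GL_N(\kk[x])$, where $N$ depends only on the shape of $\Phi$. Matrices generating the image can be computed from $\Phi$.
\end{prop}

\begin{proof}
For $j=0,1,2$, let $W_j$ be the quotient of $W/U$ by the layers with $j\in S$. These layers form a $\Gamma$-submodule, so $\Gamma$ acts on $W_j$. The top layer lies in $U$, and every other $S$ misses some $j$. Therefore $W/U$ embeds in $W_0\oplus W_1\oplus W_2$.

We have $W_0\simeq M^4$ and $W_1\simeq M^3\oplus M/K_1$. Both are free $O_1$-modules of finite rank, on which $\Gamma$ acts $O_1$-linearly. Likewise $W_2\simeq M^3\oplus M/K_2$ is free of finite rank over $O_2$, with an $O_2$-linear action. Let $x$ act as $\theta_1$ on $W_0\oplus W_1$ and as $\theta_2$ on $W_2$. By Lemma \ref{ring}, the sum of the three is a free $\kk[x]$-module of finite rank, and $G_\Phi$ acts on it by affine maps.

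An element of the kernel of this action lies in $\Gamma$. If it also lies in $A_0\times A_1\times A_2$, it is trivial, as one sees by applying it to $M\eps_\emptyset$ and reading the layers $\eps_0,\eps_1,\eps_2$. So the action becomes faithful once combined with the projection of $G_\Phi$ onto $T_0\times T_1\times T_2\simeq\Z^8$. The latter embeds in $\GL_{12}(\kk[x])$, because $\Z^2$ embeds in $O^\times\subset\GL_3(\kk[\theta])$. All the bases and matrices involved are explicit.
\end{proof}

\subsection{Finite presentability}

Call {\bf components} of $\Phi$ the classes of the equivalence relation on $\Sigma\times\N$ generated by $c\sim\Phi(c)$. Two configurations lie in the same component if and only if their forward orbits meet.

\begin{prop}\label{crit}
The group $G_\Phi$ is finitely presented if and only if $\Phi$ has finitely many components.
\end{prop}

\begin{proof}
Take a finite set of $O_2$-generators of $K_2\eps_{01}$ and a finite set of $O_1$-generators of $K_1\eps_{02}$. Their normal closure in $\tilde G$ is
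\[U_0=K_2\,\eps_{01}\oplus K_1\,\eps_{02}\oplus(K_1+K_2)\,\eps_{012}.\]
By Proposition \ref{fp}, the group $\tilde G/U_0$ is finitely presented. Its quotient $G_\Phi$ by the central subgroup $U/U_0$ is thus finitely presented if and only if $U/U_0$ is finitely generated. Now $U/U_0\simeq M/(K_1+K_2)$ is the free $\kk$-module on the pairs formed by an element of $\mathcal B$ and a component.
\end{proof}

\subsection{The lower bound}

\begin{prop}\label{low}
If $\Phi$ is mortal, then $G=G_\Phi$ is finitely presented, and
\[\tau(q,n)\le C\bigl(2^n+\delta_G(C2^n)\bigr)\qquad\text{for all }(q,n)\in\Sigma\times\N.\]
\end{prop}

\begin{proof}
Generate $\tilde G$ by generators of $\Gamma$ together with $R$-generators of $M\eps_\emptyset$. Let $\mathcal U$ be the finite set consisting of the generators used in the previous proof and of the elements $(\xi\otimes c')\eps_{012}$ with $\xi\in\mathcal B$ and $c\in\Omega\cap(\Sigma\times\N)$. Every component meets $\Omega$, so $\mathcal U$ normally generates $U$. We present $G$ by adding words for the elements of $\mathcal U$ to a finite presentation of $\tilde G$.

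Fix $c=(q,n)\in\Sigma\times\N$; we may assume that $c\notin\Omega$. Consider
\[w=(1\otimes c')\,\eps_{012}\in U .\]
For $v\in M\eps_\emptyset$ we have $\theta_1v=\mathsf t_1\cdot v+(\mathsf t_1\mathsf s_1)^{-1}\cdot v$. So multiplication by $\theta_1$ takes an element of word length $\ell$ to one of length at most $2\ell+6$. Since $c'$ is obtained from a configuration of value less than $m$ by applying $\theta_1$ at most $n$ times, $(1\otimes c')\eps_\emptyset$ has length at most $C2^n$. Taking commutators with $y_0$, $y_1$ and $y_2$, we see that $w$ is represented by a word of length at most $C2^n$.

This word is a relation of $G$. Apply Lemma \ref{conj} to it, and evaluate the resulting expression in $\tilde G$. The relators of $\tilde G$ disappear, and we obtain in $W$
\begin{equation}\label{sum}
w=\sum_k\pm\,\gamma_k\cdot u_k,
\end{equation}
where $u_k\in\mathcal U$ and each $\gamma_k\in\Gamma$ has length at most $L=C(2^n+\delta_G(C2^n))$.

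Define the degree of an element of $W$ as the largest value of a configuration occurring in it, with respect to our basis. A generator of $\Gamma$, or its inverse, raises the degree by at most a constant. So every term of \eqref{sum} has degree at most $CL$.

The orbit of $c$ has $\tau(c)$ distinct points outside $\Omega$. One of them, say $p$, therefore has value at least $\tau(c)/|\Sigma|-1$. Let $E$ be the set of configurations whose forward orbit contains $p$. Then $c\in E$ and $E\cap\Omega=\emptyset$. Moreover, a configuration $d\ne p$ lies in $E$ if and only if $\Phi(d)$ does. Let $\lambda:M\to\kk$ be the linear form equal to $1$ on $1\otimes d'$ and $1\otimes d''$ for $d\in E$, and to $0$ on the other basis elements. It vanishes on $K_1$, and on the elements $\xi\otimes d'$ with $d\in\Omega$. It also vanishes on $\varphi_2(v)-v$ whenever $1\otimes p''$ does not occur in $v$.

Apply $\lambda$ to the top layer of \eqref{sum}. The left side gives $1$. On the right side, the top layer of each term lies in $K_1$, or lies in $K_2$, or is $\pm\,\xi\otimes d'$ with $d\in\Omega$. So $1\otimes p''$ occurs in some term, and the value of $p$ is at most $CL$. Hence $\tau(c)\le CL$.
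\end{proof}

\subsection{Concluding step for solvable groups}

\begin{proof}[Proof of Theorems \ref{tB} and \ref{tA}]
The systems $\Phi_e$ all have the same shape. By Proposition \ref{lin}, the groups $G_{\Phi_e}$ all embed in one group $\GL_N(\kk[x])$. Given $f$, choose $e$ as in Lemma \ref{growth}. Then $\Phi_e$ is mortal, and Proposition \ref{low} shows that $G_{\Phi_e}$ is finitely presented and that its Dehn function satisfies \eqref{record}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tC}]
Given a Turing machine, one can compute an index $e$ such that $f_e$ is total if the machine halts on the empty input, and is nowhere defined otherwise. By Propositions \ref{univ} and \ref{crit}, the group $G_{\Phi_e}$ is finitely presented exactly in the first case. By Proposition \ref{lin}, generating matrices for it can be computed.
\end{proof}

\section{Fibre products and groups of integral matrices}\label{s:int}

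\subsection{From spheres to loops}

Let $Q=\langle\mathcal X\mid\mathcal R\rangle$ be a finitely presented group of type $F_3$. Let $Y$ be a $K(Q,1)$ with finite $3$-skeleton whose $2$-skeleton is the presentation complex. Write $e_r\in C_2(\tilde Y)$ for the cell of $r\in\mathcal R$ based at the origin. For a cellular $2$-cycle $z$ of $\tilde Y$, let $\FV(z)$ be the least $\ell^1$-norm of an integral $3$-chain with boundary $z$.

An {\bf identity} is an equality $\prod_iu_ir_i^{\pm1}u_i^{-1}=1$ in the free group on $\mathcal X$, with $r_i\in\mathcal R$. Its {\bf size} is $\sum_i(1+|u_i|)$, and its {\bf cycle} is $\sum_i\pm u_ie_{r_i}$.

\begin{prop}\label{fibre}
There is a finitely presented group $G$, having a subgroup of finite index that embeds in a right-angled Artin group, such that the cycle $z$ of any identity of size $n$ satisfies $\FV(z)\le C\delta_G(Cn)$.
\end{prop}

\begin{proof}
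Rips' construction \cite{Ri} provides a group $H$ with generators $\mathcal X\cup\{a_1,a_2\}$ and two kinds of relators. Those of the first kind express each $x^{\pm1}a_jx^{\mp1}$, for $x\in\mathcal X$, as a word in $a_1,a_2$. Those of the second kind are $\rho_r=rV_r^{-1}$ for $r\in\mathcal R$, where $V_r$ is a word in $a_1,a_2$. The words are chosen so that the presentation is $C'(1/6)$ and no relator is a proper power. It is then aspherical \cite{LS}. The subgroup $K=\langle a_1,a_2\rangle$ is normal, and $H/K=Q$. Let
\[G=\{(h,h')\in H\times H:\ hK=h'K\}.\]

Since $K$ is finitely generated, $H$ is finitely presented and $Q$ is of type $F_3$, the group $G$ is finitely presented \cite{BBMS}. The group $H$ is hyperbolic and acts properly and cocompactly on a CAT(0) cube complex \cite{Wi}. So it has a subgroup of finite index that embeds in a right-angled Artin group \cite{Ag,HW}, and the same follows for $G$.

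By asphericity, a relation $w$ of $H$ bounds a unique $2$-chain in the Cayley complex of $H$. Let $\beta(w)\in C_2(\tilde Y)$ be the image of this chain under the equivariant map that sends the cell of $\rho_r$ to $e_r$ and the cells of the first kind to $0$. Then $\beta$ is additive and equivariant under conjugation. The boundary of $\beta(w)$ is the loop obtained by erasing $a_1,a_2$ from $w$.

The group $G$ is generated by the elements $(x,x)$, $(a_j,1)$ and $(1,a_j)$. A relation $w$ of $G$ has two projections $w_1,w_2$, which are relations of $H$. They become the same word when $a_1,a_2$ are erased. So $\zeta(w)=\beta(w_1)-\beta(w_2)$ is a $2$-cycle. The map $\zeta$ is additive and equivariant, and $G$ has finitely many relators. Hence
\[\FV(\zeta(w))\le C\operatorname{area}(w).\]

Given an identity $\prod u_ir_i^{\pm1}u_i^{-1}=1$ of size $n$ and with cycle $z$, consider the word
\[w=\prod_i(u_i,u_i)\,(V_{r_i},1)^{\pm1}\,(u_i,u_i)^{-1},\]
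of length at most $Cn$. The projection $w_2$ is freely trivial. Substitute $r_i=\rho_{r_i}V_{r_i}$ in the identity, and move all the conjugates of the $\rho_{r_i}^{\pm1}$ to the left. This changes the conjugating words only by elements of $K$, and leaves $w_1$ on the right. So $w_1$ is a relation of $H$, and $z+\beta(w_1)=0$. Thus $w$ is a relation of $G$ with $\zeta(w)=-z$.
\end{proof}

\subsection{A distorted intersection}

Fix a mortal system $\Phi$. Let $F$ be the free group on $x$ and the letters $g_q$, for $q\in\Sigma$. For $c=(q,n)\in\Sigma\times\Z$, put $g_c=x^ng_qx^{-n}$. The $g_c$ freely generate the subgroup $F_0$ of elements with exponent sum $0$ in $x$.

Let $J$ be the multiple HNN extension of $F$ with a stable letter $r=r_{q,i}$ for each $q\in\Sigma$ and $0\le i<m$, subject to
\[r\,x^m\,r^{-1}=x^{a_{q,i}},\qquad r\,g_{(q,i)}\,r^{-1}=g_{\Phi(q,i)}.\]
The associated subgroups are free of rank $2$. For every $c=(q,mj+i)$ we have $rg_cr^{-1}=g_{\Phi(c)}$. Let $S\subset J$ be the subgroup generated by $F_0$ and the stable letters.

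\begin{lem}\label{dist}
The group $S$ is generated by the stable letters and the $g_c$ with $c\in\Omega$. For this generating set, each $g_c$ has length at least $\tau(c)$.
\end{lem}

\begin{proof}
The first claim holds because every orbit meets $\Omega$.

Consider a word of length $\ell$ representing $g_c$. By Britton's lemma, its stable letters can be removed by at most $\ell$ pinches. Each of the two subgroups associated to $r_{q,i}$ meets $F_0$ in the subgroup generated by a subset of the basis $(g_d)$. So, after free reduction, a pinch replaces letters $g_d$ by letters $g_{d'}$ with $d'=\Phi(d)$ or $d=\Phi(d')$. In both cases $\tau(d')\le\tau(d)+1$. We end with a word in letters $g_d$ with $\tau(d)\le\ell$, and $g_c$ must be one of them.
\end{proof}

Let $\hat J$ be the HNN extension of $F\times\langle z\rangle$ with the same stable letters and relations, together with $r_{q,i}\,z^m\,r_{q,i}^{-1}=z^{a_{q,i}}$. The associated subgroups are now products of a free group of rank $2$ with $\Z$. So $\hat J$ has a finite classifying space. Killing $z$ retracts $\hat J$ onto $J$. There is an automorphism $\sigma$ of $\hat J$ that sends $x$ to $xz$ and fixes the other generators. It preserves the base and the associated subgroups, and fixes $S$ pointwise.

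\begin{lem}\label{inter}
We have $J\cap\sigma(J)=S$.
\end{lem}

\begin{proof}
If $g\in J$ and $\sigma(g)\in J$, then applying the retraction shows that $\sigma(g)=g$. We prove that such a $g$ lies in $S$, by induction on the number of stable letters in a reduced form of $g$. For $u\in F$ with exponent sum $d$ in $x$, we have $\sigma(u)=uz^d$. This settles the case $g\in F$.

Otherwise write $g=ur^{\epsilon}g'$ in reduced form, with $u\in F$ of exponent sum $d$ and $\epsilon=\pm1$. This form is also reduced in $\hat J$, and so is its image under $\sigma$. We have
\[1=g^{-1}\sigma(g)=g'^{-1}\,r^{-\epsilon}z^dr^{\epsilon}\,\sigma(g').\]
By Britton's lemma, $r^{-\epsilon}z^dr^\epsilon$ is a pinch. So $d$ is a multiple of the slope if $\epsilon=1$, and of $m$ if $\epsilon=-1$. In both cases $x^dr^\epsilon=r^\epsilon x^{d'}$ for some $d'$. Thus $g=(ux^{-d})\,r^\epsilon\,(x^{d'}g')$. The first two factors lie in $S$. The third is therefore fixed by $\sigma$, and it has fewer stable letters than $g$.
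\end{proof}

\subsection{Spheres with large filling volume}

Define three HNN extensions, in each of which the stable letter centralizes the indicated subgroup:
\[B=\langle J,s\mid[s,S]\rangle,\qquad A=\langle\hat J,s\mid[s,\sigma(J)]\rangle,\qquad Q=\langle A,\ell\mid[\ell,B]\rangle .\]
The last definition makes sense because $B$ embeds in $A$, by Lemma \ref{inter} and Britton's lemma. The group $B$ is finitely presented by Lemma \ref{dist}. An HNN extension of a group of type $F_3$ over a finitely presented subgroup is of type $F_3$. So $A$ and $Q$ are of type $F_3$.

We choose presentations as follows. The generators of $J$ include those of $S$. The presentation of $B$ adds $s$ and its commutators with the generators of $S$. The presentation of $A$ contains that of $B$. Extend these to classifying spaces $Y_B$ and $Y_A$, the latter with finitely many $3$-cells. Let $Y$ be obtained by gluing both ends of $Y_B\times[0,1]$ to $Y_A$, along a cellular map extending the inclusion of $2$-skeleta. This is a $K(Q,1)$ with finite $3$-skeleton. Its $2$-skeleton corresponds to the relators of $A$ and the commutators of $\ell$ with the generators of $B$.

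\begin{prop}\label{sphere}
For each $c=(q,n)$ with $n\ge1$, there is an identity of size at most $Cn^4$ whose cycle $\zeta$ satisfies $\FV(\zeta)\ge\tau(c)$.
\end{prop}

\begin{proof}
Let $\gamma=[s,\,x^ng_qx^{-n}]$, a relation of $B$. In $A$, the word $x^ng_qx^{-n}$ can be changed into $(xz)^ng_q(xz)^{-n}$ with $O(n^2)$ relators, and $s$ commutes with $xz$ and with $g_q$. So $\gamma$ has area $O(n^2)$ in $A$.

The word $\ell\gamma\ell^{-1}\gamma^{-1}$ can now be filled in two ways. We can fill $\gamma$ twice in $A$, or we can commute $\ell$ with each letter of $\gamma$. By Lemma \ref{conj}, comparing the two fillings gives an identity of size $O(n^4)$. Let $\zeta$ be its cycle, and let $\beta$ be a $3$-chain with $\partial\beta=\zeta$.

Consider the lift $\tilde Y_B\times[0,1]$ based at the origin. The part of $\zeta$ carried by its cells $(\text{edge})\times[0,1]$ is $\pm\gamma\times[0,1]$. The only $3$-cells of $\tilde Y$ adjacent to these are the cells $(2\text{-cell})\times[0,1]$ of the same lift. The part of $\beta$ carried by the latter is thus $\kappa\times[0,1]$, where $\kappa$ is a $2$-chain of $\tilde Y_B$ with $\partial\kappa=\pm\gamma$ and $\|\kappa\|_1\le\|\beta\|_1$.

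Now repeat this argument in $\tilde Y_B$. The loop $\gamma$ contains two $s$-edges, based at $1$ and at $g_c$, with opposite orientations. The only $2$-cells adjacent to $s$-edges based in $S$ are the $S$-translates of the commutators of $s$ with the generators of $S$. The part of $\kappa$ carried by these cells gives a $1$-chain in the Cayley graph of $S$, whose boundary is the difference of the vertices $g_c$ and $1$. Its norm is at least the length of $g_c$ in $S$. By Lemma \ref{dist}, we get $\|\beta\|_1\ge\tau(c)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tD}]
Given $f$, choose $e$ as in Lemma \ref{growth}, and build $Q$ from $\Phi_e$. The group $G$ of Proposition \ref{fibre} satisfies $\tau(q_0,n)\le C\delta_G(Cn^4)$ for $n\ge1$, by Proposition \ref{sphere}. This implies \eqref{record}, so $\delta_G\succcurlyeq f$. It remains to pass to a subgroup of finite index.
\end{proof}

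\section{Metabelian groups: the exponential upper bound}\label{s:meta}

\subsection{Paths and moves}

Let $G$ be a finitely presented metabelian group. After passing to a subgroup of finite index, we have an exact sequence $1\to A\to G\to Q\to1$ with $A$ abelian and $Q=\Z^k\subset\R^k$. We may assume that $k\ge1$. We write $|\cdot|$ for the Euclidean norm, and ${}^wa$ for $waw^{-1}$.

By Theorem \ref{bs} and compactness of the sphere, there are a finite set $\Lambda\subset\Z Q$ of elements acting on $A$ as the identity, and a number $\eta>0$, with the following property. For each unit vector $u$, some $\lambda\in\Lambda$ has its support in $\{\langle u,\cdot\rangle\ge\eta\}$ or in $\{\langle u,\cdot\rangle\le-\eta\}$. Let $\rho\ge\max(1,\eta)$ bound the norms of all elements of these supports, and put
\[\eps=\frac{\eta}{4\rho^2},\qquad\kappa=\frac{\eta\eps}8\le\frac1{32}.\]

Let $\mathcal T$ be the set of nonzero vectors of $Q$ of norm at most $\rho'$, where $\rho'\ge\rho$ is large. Lift $\mathcal T$ to $G$, with opposite vectors lifted to inverse elements. A {\bf path} is a word $w$ in these lifts. Its {\bf endpoint} $\bar w\in Q$ is the sum of its letters, and its {\bf length} is the sum of their norms. Approximating segments by lattice points, we see that for $\rho'$ large enough, every $v\in Q$ is the endpoint of a path $p_v$ of length at most $(1+\kappa)|v|+C$.

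\begin{lem}\label{moves}
There is a finite set of pairs $(u,u')$ of paths, with $\bar u=\bar u'$, having the following property. Call {\bf move} the replacement of a subword $u$ by $u'$. Then any two paths of length at most $r$ with the same endpoint are connected by $O(r^2)$ moves, through paths of length at most $r$.
\end{lem}

\begin{proof}
Let $\mathcal L\subset\Z^{\mathcal T}$ be the lattice of linear relations among the elements of $\mathcal T$. Write $n\sqsubseteq n'$ if $n_xn'_x\ge0$ and $|n_x|\le|n'_x|$ for all $x$. By Dickson's lemma, $\mathcal L\smallsetminus\{0\}$ has finitely many minimal elements for this order. Every $n\in\mathcal L$ is a sum of minimal elements that are $\sqsubseteq n$. As moves, we take the transpositions of two adjacent letters, and one replacement realizing each minimal element.

The difference between the multiplicity vectors of the two paths is a sum of $O(r)$ minimal elements as above. They can be applied in any order without producing a negative multiplicity. Apply first those that decrease the length; the length then never exceeds $r$. Each application requires $O(r)$ transpositions, and $O(r^2)$ more are needed at the end.
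\end{proof}

Let $\mathcal A$ be a finite generating set of the module $A$ that contains the elements $u'u^{-1}$ for all these pairs. Fix a finite presentation of $G$ on the lifts of $\mathcal T$ together with $\mathcal A$.

\subsection{Area of commutators}

For a path $w$, let $\alpha(w)$ be the largest area of $[a,{}^wb]$ for $a,b\in\mathcal A$. Note that $\alpha(w^{-1})=\alpha(w)$. Let $\Theta(r)$ be the maximum of $\alpha$ over all paths of length at most $r$.

\begin{lem}\label{half}
If two paths $w,w'$ of length at most $r$ have the same endpoint, then
\[\alpha(w')\le\alpha(w)+Cr^2\bigl(1+\Theta(r/2+C)\bigr).\]
\end{lem}

\begin{proof}
By Lemma \ref{moves}, it suffices to show that one move changes $\alpha$ by at most $2\Theta(r/2+C)+C$. Let $w=w_1uw_2$. At bounded cost, we may replace $w'$ by $w_1euw_2$, with $e\in\mathcal A$. One of $w_1,w_2$ has length at most $r/2$.

If it is $w_2$, we commute $e$ with ${}^{uw_2}b$, which turns ${}^{w'}b$ into ${}^wb$. If it is $w_1$, put $e'={}^{w_1}e$. Then $[a,{}^{w'}b]$ is conjugate to $[e'^{-1}ae',{}^wb]$, and we commute $e'$ with $a$. In both cases the commutation is performed twice, and costs at most $\Theta(r/2+C)$ each time.
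\end{proof}

\begin{prop}\label{comm}
We have $\Theta(r)\le e^{Cr}$.
\end{prop}

\begin{proof}
It suffices to prove that, for large $r$,
\begin{equation}\label{rec}
\Theta(r)\le e^{Cr}\bigl(1+\Theta((1-\kappa)r)\bigr),
\end{equation}
since the exponents then add up as a geometric series.

Let $r$ be large. Call a path \emph{good} if its length is at most $5r/4$ and its endpoint $v$ satisfies $|v|\le(1-4\kappa)r+\eta$. Then $p_v$ has length at most $(1-\kappa)r$, and also $5r/8+C\le(1-\kappa)r$. By Lemma \ref{half}, the value of $\alpha$ on a good path is at most $Cr^2(1+\Theta((1-\kappa)r))$.

Now let $w$ be a path of length at most $r$, with endpoint $v$. If $|v|\le r/2$, then $w$ is good. Otherwise, after replacing $w$ by $w^{-1}$ if necessary, there is $\lambda=\sum\lambda_xx\in\Lambda$ with $\langle v,x\rangle\ge\eta|v|$ on its support. For $a\in\mathcal A$, the relation $a=\prod_x({}^xa)^{\lambda_x}$ holds in $G$. Iterate it $d=\lfloor\eps r\rfloor$ times. At cost $C^d$, this replaces $a$ by a product of at most $C^d$ factors ${}^pa^{\pm1}$, where each $p$ is a path with $d$ letters in the support of $\lambda$. Hence
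\[\alpha(w)\le C^d\bigl(2+\max_p\alpha(p^{-1}w)\bigr).\]

The path $p^{-1}w$ has length at most $r+\rho d\le5r/4$. Since $\rho^2d\le\eta r/4\le\eta|v|$, its endpoint satisfies
\[|v-\bar p|^2\le|v|^2-2\eta d|v|+\rho^2d^2\le|v|^2-\eta d|v|.\]
So $|v-\bar p|\le|v|-\eta d/2\le(1-4\kappa)r+\eta$, and $p^{-1}w$ is good. This proves \eqref{rec}.
\end{proof}

\subsection{Area of module relations}

Let $I$ be the kernel of the natural map $(\Z Q)^{\mathcal A}\to A$.

\begin{lem}\label{division}
There is a finite set $\mathcal G\subset I$ with the following property. If $f\in I$ is supported in the ball of radius $n$, then $f$ is a sum of at most $Ce^{Cn}\|f\|_1$ terms $\pm xg$, with $g\in\mathcal G$, $x\in Q$ and $|x|\le Cn$.
\end{lem}

\begin{proof}
After a translation, $f$ lies in $I_0=I\cap\Z[z_1,\dots,z_k]^{\mathcal A}$ and has degree at most $Cn$. Give the variables and the basis vectors positive real weights that are linearly independent over the rationals. The resulting weight $\omega$ well-orders the monomials.

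Let $\mathcal G$ be a strong Gr\"obner basis of $I_0$. This is a finite subset such that the leading term of each nonzero element of $I_0$ equals that of $\nu z^\mu g$, for some $g\in\mathcal G$, some integer $\nu$ and some monomial $z^\mu$. It exists because the leading terms generate a finitely generated module and $\Z$ is principal.

Let $\gamma>0$ be such that, in each $g\in\mathcal G$, the leading monomial outweighs the others by at least $\gamma$. Choose $b>1$ with $b^\gamma\ge2\|g\|_1$ for all $g\in\mathcal G$. Define a norm by
\[\mathcal N(f)=\sum_{\mathsf m}|f_{\mathsf m}|\,b^{\omega(\mathsf m)},\]
where $\mathsf m$ ranges over the monomials. Suppose that we cancel the leading term of $f$, of weight $\omega_0$, by subtracting $\nu z^\mu g$. Then $\mathcal N$ decreases by at least $|\nu|\,b^{\omega_0}(1-\|g\|_1b^{-\gamma})\ge|\nu|/2$. Repeating this reduces $f$ to $0$, with $\sum|\nu|\le2\mathcal N(f)\le Ce^{Cn}\|f\|_1$. The leading weight decreases throughout, so all the monomials $z^\mu$ used have degree at most $Cn$.
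\end{proof}

\begin{proof}[Proof of Theorem \ref{tE}]
By Lemma \ref{moves} and Proposition \ref{comm}, two operations cost at most $e^{Cn}$ on conjugates ${}^wa$, where $a\in\mathcal A$ and $w$ is a path of length $O(n)$. We can replace $w$ by $p_{\bar w}$, and we can commute two such conjugates.

A relation of length $n$ is freely equal to a product of at most $n$ such conjugates or their inverses, followed by a path with endpoint $0$. This path is reduced to the empty one by $O(n^2)$ moves, each of which produces one more conjugate at bounded cost. So, at cost $e^{Cn}$, the relation becomes a product of $O(n^2)$ factors ${}^{p_v}a^{\pm1}$ with $|v|\le Cn$. Counting these factors with signs gives an element $f\in I$ with $\|f\|_1\le Cn^2$.

Write $f$ as in Lemma \ref{division}. To each term $\pm xg$ associate the corresponding product of factors ${}^{p_v}a^{\pm1}$. After changing paths, this product becomes a conjugate of one of finitely many fixed relations, so it has area at most $e^{Cn}$. There are at most $e^{Cn}$ factors in all. The product of all these words is therefore transformed into our relation by at most $e^{Cn}$ commutations, each of cost at most $e^{Cn}$. So the relation has area at most $e^{Cn}$.
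\end{proof}

\begin{thebibliography}{BBMS}

\bibitem[AC]{AC} S. Aanderaa, D. E. Cohen. Modular machines, the word problem for finitely presented groups and Collins' theorem. In: Word Problems II, North-Holland, 1980.

\bibitem[Ab]{Ab} H. Abels. An example of a finitely presented solvable group. In: Homological Group Theory, London Math. Soc. Lecture Note Ser. 36, 1979.

\bibitem[Ag]{Ag} I. Agol. The virtual Haken conjecture. With an appendix by I. Agol, D. Groves and J. Manning. Doc. Math. 18 (2013).

\bibitem[BBD]{BBD} J. Barnard, N. Brady, P. Dani. Super-exponential 2-dimensional Dehn functions. Groups Geom. Dyn. 6 (2012).

\bibitem[Ba]{Ba} G. Baumslag. A finitely presented metabelian group with a free abelian derived group of infinite rank. Proc. Amer. Math. Soc. 35 (1972).

\bibitem[BBMS]{BBMS} G. Baumslag, M. Bridson, C. F. Miller III, H. Short. Fibre products, non-positive curvature, and decision problems. Comment. Math. Helv. 75 (2000).

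\bibitem[BS]{BS} R. Bieri, R. Strebel. Valuations and finitely presented metabelian groups. Proc. London Math. Soc. (3) 41 (1980).

\bibitem[BT]{BT} N. Brady, H. C. Tran. Superexponential Dehn functions inside CAT(0) groups. Preprint, 2021.

\bibitem[Br]{Br} M. Bridson. On the subgroups of right-angled Artin groups and mapping class groups. Math. Res. Lett. 20 (2013).

\bibitem[Co]{Co} J. H. Conway. Unpredictable iterations. In: Proceedings of the 1972 Number Theory Conference, University of Colorado, Boulder.

\bibitem[CT]{CT} Y. Cornulier, R. Tessera. Geometric presentations of Lie groups and their Dehn functions. Publ. Math. Inst. Hautes \'Etudes Sci. 125 (2017).

\bibitem[HW]{HW} F. Haglund, D. Wise. Special cube complexes. Geom. Funct. Anal. 17 (2008).

\bibitem[HsW]{HsW} T. Hsu, D. Wise. On linear and residual properties of graph products. Michigan Math. J. 46 (1999).

\bibitem[Kh]{Kh} O. Kharlampovich. A finitely presented solvable group with unsolvable word problem. Izv. Akad. Nauk SSSR Ser. Mat. 45 (1981).

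\bibitem[KMS]{KMS} O. Kharlampovich, A. Myasnikov, M. Sapir. Algorithmically complex residually finite groups. Bull. Math. Sci. 7 (2017).

\bibitem[Ko]{Ko} T. Koberda. Right-angled Artin groups and a generalized isomorphism problem for finitely generated subgroups of mapping class groups. Geom. Funct. Anal. 22 (2012).

\bibitem[LZ]{LZ} R. Lipton, Y. Zalcstein. Word problems solvable in logspace. J. Assoc. Comput. Mach. 24 (1977).

\bibitem[LS]{LS} R. Lyndon, P. Schupp. Combinatorial Group Theory. Springer, 1977.

\bibitem[Mi]{Mi} M. Minsky. Computation: Finite and Infinite Machines. Prentice-Hall, 1967.

\bibitem[Ri]{Ri} E. Rips. Subgroups of small cancellation groups. Bull. London Math. Soc. 14 (1982).

\bibitem[Wa]{Wa} W. Wang. Dehn functions of finitely presented metabelian groups. J. Group Theory 24 (2021).

\bibitem[Wi]{Wi} D. Wise. Cubulating small cancellation groups. Geom. Funct. Anal. 14 (2004).

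\end{thebibliography}

\end{document}
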